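\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Poi}{\operatorname{Pois}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
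\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\MP}{M\'ezard--Parisi}
\title{The color-symmetric \MP\ formula\\ for diluted models with prescribed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the infimum in the \MP\ formula for the antiferromagnetic Potts model can be taken over trials whose law is invariant under permutations of the colors. This answers a question of Panchenko. We also extend the formula from Poisson degrees to every degree distribution with finite mean, which includes random regular graphs and hypergraphs. As a consequence, independent random permutations on the edges change neither the free energy nor the ground state energy. With two colors, this expresses the maximum cut of a sparse random graph through the ground state energy of the $\pm J$ spin glass, and proves the antiferromagnetic half of a conjecture of Zdeborov\'a and Boettcher.
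\end{abstract}

\section{Introduction}\label{sec:intro}

In this paper, we strengthen Panchenko's \MP\ formula for the antiferromagnetic Potts model \cite[Theorem~2.4]{Potts} in two ways. First, we prove that color-symmetric trials suffice. This was left open in \cite[Remark~2.5]{Potts}, where a symmetry of the two-replica overlap matrices is announced. Second, we allow an arbitrary degree distribution with finite mean in place of the Poisson distribution. Both results hold at every positive temperature and for every arity. They apply to all bounded interactions that satisfy the convexity condition of the interpolation method, with any group of color symmetries.

The symmetry lets us compare different models. A symmetric trial cannot detect a permutation applied to an argument of a clause, so the Potts antiferromagnet has the same free energy as its randomly permuted version. For two colors, the Ising antiferromagnet and the $\pm J$ spin glass have the same free energy at every fixed degree.

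Let us describe the proof. We add to the model a small density of one-site fields driven by an auxiliary hierarchy, which we call probes. Each probe has a rare mark, and the conditional probability of this mark measures a prescribed function of the local hierarchy of color distributions. An integration by parts shows that the marks decorrelate at any level whose parameter is close to the next one. This gives the \MP\ formula in the presence of arbitrary hierarchical fields. We then apply this formula to the model that contains the probes themselves. Its free energy is convex in the strength of a mark and, being an infimum of smooth functions, it is also semiconcave. The number of marks therefore concentrates, even when the probes are chosen symmetrically. It follows that the random trial produced by the cavity computation is close to its mean, which is symmetric.

Section~\ref{sec:model} states the results. Section~\ref{sec:cavity} sets up the cavity computation, Section~\ref{sec:decor} constructs the probes, and Section~\ref{sec:proof} completes the argument. The upper bound is in Appendix~\ref{sec:upper}. We do not use the known lower bounds for Poisson models. The only result we import from spin glass theory is the cascade identity \eqref{eq:rpc}.

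\paragraph{Related work.}
The hierarchical ansatz for diluted models is due to M\'ezard and Parisi \cite{MP}. The corresponding upper bounds were proved by Franz and Leone \cite{FL}, by Panchenko and Talagrand \cite{PT} and, for the Potts model, by Contucci, Dommers, Giardin\`a, and Starr \cite{CDGS}. Matching lower bounds were obtained for Ising spins by OpenAI \cite{OAI} and by Panchenko \cite{Ising}, and for finite alphabets in \cite{Potts}. The zero-temperature formula for $K$-SAT is in \cite{SAT}. These four papers concern Poisson degrees. For prescribed degrees, the existence of limits is proved in \cite{BGT,Salez} and hierarchical upper bounds in \cite{FLT,LO}. Coja-Oghlan and Perkins \cite{CP} gave a variational formula for regular graphs in terms of invariant kernels, and we follow them in keeping a reservoir of unmatched half-edges.

Our lower bound is closest to that of \cite{OAI}. From that paper we take the use of a finite auxiliary hierarchy with marked perturbations, the encoding of a site by successive conditional laws, and the idea of shifting a level by one step at a cost controlled by a martingale. Lemmas~\ref{lem:signs}--\ref{lem:read} replace its expansions over replica trees. Lemma~\ref{lem:signs} is a computation of Ghirlanda--Guerra type \cite{GG}, related to Mourrat's concentration of the overlap given a cascade \cite{Mourrat}. The passage from pairwise to joint decorrelation goes back to Bapst and Coja-Oghlan \cite{BCO}.

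For fully connected models, symmetric optimizers were found by Bates and Sohn \cite{BS}, Chen \cite{Chen}, and Issa \cite{Issa}. Deducing differentiability from convexity and a variational formula is a standard argument \cite{Pdiff}. Its use to obtain symmetry of overlaps appears in \cite{BS,Chen} and \cite[Remark~2.5]{Potts}.

Zdeborov\'a and Boettcher \cite{ZB} conjectured that the ground state energy of the $\pm J$ model at zero magnetization on a random regular graph does not depend on the fraction $\rho$ of antiferromagnetic bonds. They also predicted that $\rho=1/2$ and $\rho=1$ are equivalent on other sparse random graphs. Dembo, Montanari, and Sen \cite{DMS} determined the extremal cuts up to $o(\sqrt d)$ per vertex as the degree $d$ grows, in agreement with this conjecture. At fixed degree, Aronow and Lopatto \cite{AL} proved that the maximum cut and the maximum bisection of a random regular graph have the same density. Dani, Moore, and Olson \cite{DMO} conjectured that ordinary and permuted coloring have the same threshold.

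\section{Models and main results}\label{sec:model}

\subsection{Diluted models with prescribed degrees}

Fix $q,K\ge2$, a probability vector $\pi$ on $[q]$, and a random nonnegative integer $D$ with mean $d\in(0,\infty)$. Let $d_1,\ldots,d_N$ be a degree sequence, possibly random, with sum $KM_N$ for an integer $M_N$. We assume that the expected Wasserstein distance $W_1$ between its empirical law and the law of $D$ tends to zero. Vertex $i$ receives $d_i$ half-edges. We match the half-edges uniformly to the $KM_N$ argument positions, or \emph{slots}, of $M_N$ clauses, and write $i(e,j)$ for the vertex in slot $j$ of clause $e$.

The clauses are independent copies of $\theta=\log(1-\psi)$. Here $\psi:[q]^K\to\R$ is a random function with $|\psi|\le\psi_*$ for a constant $\psi_*<1$, and its law is invariant under permutations of the arguments. The partition function is
\begin{equation}\label{eq:Z}
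 Z_N=\sum_{\sigma\in[q]^N}\prod_{i\le N}\pi(\sigma_i)\,
 \exp\sum_{e\le M_N}\theta_e(\sigma_{i(e,1)},\ldots,\sigma_{i(e,K)}).
\end{equation}
For probability vectors $R_1,\ldots,R_K$ on $[q]^n$, let
\[
 \Psi_n(R_1,\ldots,R_K)=\E\sum_{a^1,\ldots,a^K\in[q]^n}\
 \prod_{j\le K}R_j(a^j)\prod_{\ell\le n}\psi(a^1_\ell,\ldots,a^K_\ell).
\]
The convexity condition is
\begin{equation}\label{eq:convex}
 R\mapsto\Psi_n(R,\ldots,R)\quad\text{is convex for every }n\ge1.
\end{equation}
A \emph{symmetry group} is a group $\Gamma$ of permutations of $[q]$ such that every $g\in\Gamma$ preserves $\pi$, and $\psi(g\,\cdot,\ldots,g\,\cdot)$ has the same law as $\psi$. The trivial group is allowed.

\subsection{The \MP\ functional}

We will combine hierarchies with different parameters, so we attach the parameters to the random variables. A \emph{timed family} is a finite family of independent random elements, each labeled by a \emph{time} in $[0,1]$. A \emph{timed variable} is a measurable function of such a family. A copy of it uses an independent copy of the family, with the same times. The elements with time $0$ form the \emph{disorder}, and $\E$ averages over them.

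Freeze the disorder, and take a \emph{grid} $0<\zeta_1<\cdots<\zeta_L=1$ containing all positive times. Let $\cF_j$ be generated by the elements with times in $(0,\zeta_j]$, with $\cF_0$ trivial. For a probability measure $Q$ on $\cF_L$ and a bounded variable $X$, define
\begin{equation}\label{eq:rec}
 X_L=X,\qquad X_{j-1}=\zeta_j^{-1}\log Q\bigl[e^{\zeta_jX_j}\mid\cF_{j-1}\bigr],
 \qquad \Phi_Q(X)=X_0.
\end{equation}
We write $\Phi$ when $Q$ is the product law $P$ of the family. Unused grid points do not affect $\Phi$.

\begin{definition}[Trials and the functional]\label{def:trial}
A \emph{trial} is a timed variable $\tau$ with values in $[q]$. It is \emph{symmetric} if $\tau=g\tau'$, where $g$ is an element of the timed family that is uniform on $\Gamma$, and $\tau'$ is a function of the other elements. We set
\begin{equation}\label{eq:P}
 \cP(\tau)=\E\Phi\Bigl(\sum_{\nu\le D}\theta_\nu(\tau_{\nu,1},\ldots,\tau_{\nu,K-1},\sigma_0)\Bigr)
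 -\frac{d(K-1)}K\,\E\Phi\bigl(\theta(\tau_1,\ldots,\tau_K)\bigr).
\end{equation}
Here the $\tau_{\nu,j}$ and $\tau_j$ are copies of $\tau$, the degree $D$ and the clauses have time $0$, and $\sigma_0\sim\pi$ has time $1$.
\end{definition}

To compare this with the usual notation, let $(V_\alpha)_{\alpha\in\mathbb N^{L-1}}$ be the Ruelle probability cascade with parameters $\zeta_1,\ldots,\zeta_{L-1}$. For $j<L$, place an independent copy of the elements with time $\zeta_j$ at each vertex of depth $j$. Let $X_\alpha$ be $X$ evaluated along the path to $\alpha$, and let $\E_1$ integrate the elements with time $1$. The cascade identity \cite[Chapter~2]{book} states that
\begin{equation}\label{eq:rpc}
 \E\Phi(X)=\E\log\sum_\alpha V_\alpha\,\E_1e^{X_\alpha},
\end{equation}
where the expectation on the right also averages the weights and the copies. A trial with only positive times therefore corresponds to a trial in \cite[Definition~2.1]{Potts}, through the color probabilities $m_{\alpha,a}=\E_1\one\{\tau_\alpha=a\}$. If $\tau$ is symmetric, the law of the whole array $(m_\alpha)$ is $\Gamma$-invariant, since multiplying all copies of $g$ by a fixed group element preserves their joint law.

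\begin{theorem}[Symmetric \MP\ formula]\label{thm:main}
Assume \eqref{eq:convex}, and let $\Gamma$ be a symmetry group. Then, in $L^1$,
\begin{equation}\label{eq:main}
 \lim_{N\to\infty}\frac1N\log Z_N=\inf_\tau\cP(\tau)=\inf_{\tau\ \mathrm{symmetric}}\cP(\tau).
\end{equation}
Both infima may be restricted to trials with only positive times. Without \eqref{eq:convex}, we still have $\liminf N^{-1}\E\log Z_N\ge\inf_\tau\cP(\tau)$.
\end{theorem}

Convergence in $L^1$ survives conditioning on events whose probability is bounded below. Thus \eqref{eq:main} and its corollaries also hold for uniformly random simple regular graphs.

\subsection{The Potts model and random permutations}

The antiferromagnetic Potts model at inverse temperature $\beta\in[0,\infty)$ has uniform $\pi$ and
\[
 \psi(a_1,\ldots,a_K)=(1-e^{-\beta})\one\{a_1=\cdots=a_K\}.
\]
Here $\Psi_n(R,\ldots,R)=(1-e^{-\beta})^n\sum_aR(a)^K$ is convex, and $\Gamma=S_q$ is a symmetry group. The hypergraph with $\Poi(dN/K)$ independent uniform $K$-tuples is, given its degrees, the model above, with $D\sim\Poi(d)$. In this case \eqref{eq:rpc} shows that $\log q+\cP$ is the functional $\cP_{K,d,\beta}$ of \cite{Potts}. Theorem~\ref{thm:main} thus has the following special case.

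\begin{corollary}[Color symmetry]\label{cor:potts}
For all $q,K\ge2$, $d>0$, and finite $\beta\ge0$, the infimum in \cite[Theorem~2.4]{Potts} can be restricted to trials for which the law of the array $(m_\alpha)$ is invariant under all permutations of the colors.
\end{corollary}

To \emph{twist} a clause is to replace it by $\theta(g_1\,\cdot,\ldots,g_K\,\cdot)$, with independent uniform $g_j\in\Gamma$.

\begin{corollary}[Random permutations]\label{cor:twist}
Assume \eqref{eq:convex}, and twist each clause independently with probability $\vartheta\in[0,1]$. The limit of $N^{-1}\log Z_N$ does not depend on $\vartheta$. In the Potts model, let $\mathcal E_N$ be the minimum over $\sigma$ of the number of violated clauses, meaning those with $\psi\ne0$. Then $\mathcal E_N/N$ converges in $L^1$ to a constant that does not depend on $\vartheta$.
\end{corollary}

\begin{corollary}[Maximum cut and the spin glass]\label{cor:cut}
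Let $K=2$, and give the edges independent signs $J_{ij}$ equal to $-1$ with probability $\rho$. There is a constant $e_*$, depending only on the law of $D$, such that for every $\rho\in[1/2,1]$, in $L^1$,
\[
 \frac1N\max_{\sigma\in\{\pm1\}^N}\sum_{\text{edges }ij}J_{ij}\sigma_i\sigma_j\to e_*,
 \qquad \frac{\operatorname{MaxCut}}N\to\frac d4+\frac{e_*}2.
\]
The first limit is unchanged under the constraint $|\sum_i\sigma_i|\le1$.
\end{corollary}

\begin{remark}[Scope]
Corollary~\ref{cor:cut} proves the conjecture of \cite{ZB} for $\rho\ge1/2$. We do not treat $\rho<1/2$, and in particular the minimum bisection, because \eqref{eq:convex} fails there. Corollary~\ref{cor:twist} gives the version of the conjecture of \cite{DMO} in which $o(N)$ violated edges are allowed, but not its version for proper colorings. Finally, we work with bounded clauses of one arity, whereas the Poisson lower bound in \cite[Theorem~2.3]{Potts} allows unbounded clauses of many arities.
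\end{remark}

\section{Hierarchical fields and the cavity functional}\label{sec:cavity}

\subsection{Tilted measures}

Put $\zeta_0=0$ and $\delta_j=\zeta_{j+1}-\zeta_j$. In this subsection $P$ may be any probability measure on $\cF_L$. If $(X_j)$ is the recursion \eqref{eq:rec} under $P$, the \emph{tilt of $P$ by $X$} is the probability measure $Q$ with density
\begin{equation}\label{eq:density}
 \varrho=\prod_{j=1}^Le^{\zeta_j(X_j-X_{j-1})}=\exp\Bigl(X-\sum_{j=0}^{L-1}\delta_jX_j\Bigr).
\end{equation}
The $j$th factor has conditional mean one given $\cF_{j-1}$. Hence the density on $\cF_k$ is the product of the first $k$ factors.

\begin{lemma}\label{lem:calc}
Let $Q$ be the tilt of $P$ by $X$.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item $X_j$ is nondecreasing in $X$ and in each parameter, and is $1$-Lipschitz in $X$ for the supremum norm. Also, $\Phi$ is additive on functions of disjoint parts of a timed family.
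\item $\Phi_P(X+U)=\Phi_P(X)+\Phi_Q(U)$, and the tilt of $P$ by $X+U$ is the tilt of $Q$ by $U$.
\item Let $B$ be a bounded random vector and $m_j=Q[B\mid\cF_j]$. At $y=0$, the function $y\mapsto(X+y\cdot B)_j$ has gradient $m_j$, and for $j<L$ its Hessian $\mathsf H_j$ satisfies
\[
 \zeta_{j+1}\Cov_Q(B\mid\cF_j)\preceq\mathsf H_j\preceq\Cov_Q(B\mid\cF_j).
\]
If the coordinates of $B$ lie in $[-1,1]$, all partial derivatives of orders one to three are bounded by a constant depending only on $L$.
\item Allow any nondecreasing parameters in $[0,1]$, where parameter $0$ means conditional expectation. If two such sequences differ by at most $\delta\le1$ in each entry and $|X|\le b$, the two values of $X_0$ differ by at most $(2b+b^2)\sqrt\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow by backward induction, with Jensen's inequality for the monotonicity in the parameters. For (c), differentiating \eqref{eq:rec} gives
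\[
 \nabla X_{j-1}=Q[\nabla X_j\mid\cF_{j-1}],\qquad
 \mathsf H_{j-1}=Q[\mathsf H_j\mid\cF_{j-1}]+\zeta_j\Cov_Q(m_j\mid\cF_{j-1}).
\]
Thus $\mathsf H_j=\sum_{l>j}\zeta_lQ[(m_l-m_{l-1})(m_l-m_{l-1})^{\mathsf T}\mid\cF_j]$. The same sum without the factors $\zeta_l$ is $\Cov_Q(B\mid\cF_j)$. One more differentiation bounds the third derivatives by induction.

For (d), denote the second sequence and its recursion by primes. Let $c=1+\sqrt\delta$, and let $j\ge0$ be the last index with $\zeta_j\le\sqrt\delta$. For $l>j$ we have $\zeta'_l\le c\zeta_l$, so $X'_j\le c^{-1}(cX)_j\le X_j+2b\sqrt\delta$. For $l\le j$ we have $\zeta'_l\le2\sqrt\delta$, so monotonicity and Hoeffding's lemma give $X'_0\le P[X'_j]+b^2\sqrt\delta$. Since $P[X_j]\le X_0$, this bounds $X_0'-X_0$. Now exchange the two sequences.
\end{proof}

\subsection{A model with free half-edges}

Until Section~\ref{sec:end}, we assume that $D\le D_*$ for a constant $D_*$. A \emph{field} is a timed random function $f:[q]\to\R$ bounded by a constant. Let $\eps\in[0,1)$ and $h_N=dN-N^{2/3}$, with $N$ large. The model $\cM_N(\eps,f)$ has independent degrees distributed as $D$, and independent numbers
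\[
 M\sim\Poi\bigl((1-\eps)h_N/K\bigr),\qquad n\sim\Poi(\eps h_N)
\]
of clauses and of copies of $f$. Each field has one slot. We attach the $KM+n$ slots to the half-edges by a uniform injection, and attach nothing if there are too many slots. These choices and the clauses are part of the disorder. The spins are independent with law $\pi$ and have time $1$. Let $H_N$ be the sum of the attached clauses and fields, and put
\[
 F_N(\eps,f)=N^{-1}\E\Phi(H_N).
\]
From now on $Q$ is the tilt of $P$ by $H_N$, and conditioning on $\cF_j$ refers to $Q$. When fresh timed elements appear, we extend $Q$ by taking its product with their law.

Outside an event of probability $O(e^{-cN^{1/3}})$, at least $N^{2/3}/2$ half-edges are free. Increasing $M$ or $n$ by one amounts to attaching a new factor to uniformly chosen free half-edges. We write $\iota,\iota',\iota_1,\ldots$ for the vertices of independent uniform free half-edges, and $\Av$ for the average over them. The exceptional event, and the difference between sampling boundedly many free half-edges with and without replacement, contribute only to the error terms $o(\cdot)$ below. We will not mention them again.

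\begin{lemma}\label{lem:stable}
For any degree sequence $\mathbf d$ and counts with $KM+n\le\sum_id_i$, let $\mathsf a(\mathbf d,M,n)$ be the mean of $\Phi(H_N)$ given these data. Then
\[
 |\mathsf a(\mathbf d,M,n)-\mathsf a(\mathbf d',M',n')|\le C\bigl(\nrm{\mathbf d-\mathbf d'}_1+|M-M'|+|n-n'|\bigr),
\]
and the conditional variance is at most $C(M+n)$. The constant depends only on $K$, $\psi_*$, and $\sup|f|$. In particular, $\E|\Phi(H_N)-\E\Phi(H_N)|=O(\sqrt N)$ in $\cM_N(\eps,f)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:calc}(a), adding or changing one factor changes $\Phi(H_N)$ by at most $C$. To compare $\mathbf d$ with a sequence having one more half-edge, sample the injection for the larger sequence. If the extra half-edge is used, move its slot to a uniform free half-edge. The result is a uniform injection for $\mathbf d$, and at most one factor has changed. Passing through $(\mathbf d\vee\mathbf d',M\wedge M',n\wedge n')$ proves the first claim. For the variance, reveal the disorder of each factor and the position of each slot one at a time. Transposing two half-edges changes at most two factors, so the martingale increments are bounded.
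\end{proof}

Given $D$, let $D''$ be binomial with parameters $(D,\eps)$, and let $D'=D-D''$. For an array of input colors $\mathbf a=(a_{\nu,j})$, define with fresh randomness
\[
 A(\mathbf a)=\sum_{\nu\le D'}\theta_\nu(a_{\nu,1},\ldots,a_{\nu,K-1},\sigma_0)+\sum_{\nu\le D''}f_\nu(\sigma_0),
 \qquad c_\eps=\frac{(1-\eps)d(K-1)}K.
\]
The functional of this model is
\[
 \cP_{\eps,f}(\tau)=\E\Phi\bigl(A((\tau_{\nu,j}))\bigr)-c_\eps\E\Phi\bigl(\theta(\tau_1,\ldots,\tau_K)\bigr).
\]
It equals $\cP(\tau)$ when $\eps=0$.

\begin{theorem}[The formula with hierarchical fields]\label{thm:fields}
For every $\eps\in[0,1)$ and every field $f$, we have $\liminf F_N(\eps,f)\ge\inf_\tau\cP_{\eps,f}(\tau)$. Under \eqref{eq:convex}, $F_N(\eps,f)$ converges to this infimum.
\end{theorem}

We prove the lower bound in Section~\ref{sec:lower} and the upper bound in Appendix~\ref{sec:upper}.

\subsection{The cavity functional}

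The cavity functional of Aizenman, Sims, and Starr \cite{ASS} takes its inputs from the free half-edges:
\[
 \cC_N=\E\Av\Phi_Q\bigl(A((\sigma_{\iota_{\nu,j}}))\bigr)-c_\eps\E\Av\Phi_Q\bigl(\theta(\sigma_{\iota_1},\ldots,\sigma_{\iota_K})\bigr).
\]

\begin{lemma}\label{lem:ass}
For $\eps\in(0,1)$, we have $\E\Phi(H_{N+1})-\E\Phi(H_N)=\cC_N+o(1)$, uniformly over fields with a given bound.
\end{lemma}

\begin{proof}
Let $(\mathbf D,M,n)$ be the degrees and counts of $\cM_N$. Realize the counts of $\cM_{N+1}$ as $M+M_1$ and $n+n_1$, where $M_1,n_1$ are independent Poisson variables with means tending to $(1-\eps)d/K$ and $\eps d$. Delete vertex $N+1$, along with the $J'$ clauses and $J''$ fields attached to it. Condition on the degrees, the counts, and the slots attached to this vertex. What remains is the uniform model with data
\begin{equation}\label{eq:remainder}
 (\mathbf D,\ M+M_1-J',\ n+n_1-J''),
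\end{equation}
and the other slots of the deleted clauses occupy uniformly chosen free half-edges of that model.

The fractions of half-edges used by clauses and by fields tend to $1-\eps$ and $\eps$. Hence, up to $o(1)$ in total variation, no clause meets vertex $N+1$ twice, and $(J',J'')$ is a copy of $(D',D'')$ independent of $(\mathbf D,M,n,M_1,n_1)$. Moreover, a fixed shift changes the law of $(M,n)$ by $o(1)$ in total variation. By Lemma~\ref{lem:calc}(b), restoring the vertex therefore increases the mean of $\Phi$ by the first term of $\cC_N$, up to $o(1)$.

It remains to compare \eqref{eq:remainder} with $(\mathbf D,M,n)$. Let $I_N$ and $I'_N$ be the mean increments of $\Phi(H_N)$ when one clause or one field is added. By telescoping and the same shift property, for fixed integers $u,v$,
\[
 \E\bigl[\mathsf a(\mathbf D,M+u,n+v)-\mathsf a(\mathbf D,M,n)\bigr]=uI_N+vI'_N+o(1).
\]
The bracket is bounded by $C(|u|+|v|)$, so we may average over $u=M_1-J'$ and $v=n_1-J''$. Their means tend to $-c_\eps$ and $0$. By Lemma~\ref{lem:calc}(b), $-c_\eps I_N$ is the second term of $\cC_N$, up to $o(1)$.
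\end{proof}

\section{Decorrelation of the conditional laws}\label{sec:decor}

To turn $\cC_N$ into a value of the functional, we must show that different free half-edges evolve almost independently along the hierarchy. We first treat observables that are fixed functions of the timed family. Probes will then transfer the estimate to conditional laws, which depend on $Q$.

\subsection{Two nearby times}

\begin{lemma}\label{lem:signs}
Let $H$ be a bounded timed variable and $B$ a timed vector in $[-1,1]^n$, with frozen disorder. For $l\le L$, let $e_l$ be a fresh uniform element of $\{\pm1\}^n$ with time $\zeta_l$. Let $x$ be uniform on $[\xi,2\xi]^L$, where $0<\xi\le1$, and let $Q$ be the tilt of $P$ by $H+\sum_lx_l\,e_l\cdot B$. Then, for $1\le j<L$,
\[
 \E_xQ\nrm{\Cov(B\mid\cF_j)}_{\mathrm{HS}}^2
 \le n^2\Bigl(\frac{\delta_j}{\zeta_{j+1}}+C_\zeta\xi\Bigr)+C_\zeta\Bigl(\frac n\xi\Bigr)^{3/2},
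\]
where the norm is the Hilbert--Schmidt norm and $C_\zeta$ depends only on the grid.
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:calc}(c), and put $u=B\cdot m_j$, so that $|u|\le n$. Fix a level $k$ and a coordinate $\nu$, and regard $y=x_ke_k^\nu$ as a real variable. The terms $X_l$ with $l<k$ do not depend on its value, while $\partial_yX_l=m_l^\nu$ for $l\ge k$. By \eqref{eq:density},
\[
 \partial_y\log\varrho=B^\nu-\sum_{l=k}^{L-1}\delta_lm_l^\nu,
 \qquad \partial_yu=\one\{k\le j\}(\mathsf H_jB)^\nu.
\]
The first two derivatives of $\log\varrho$ are $O(1)$, and those of $u$ are $O(n)$. For a smooth function $G$ and a uniform sign $e$, Taylor's formula gives
\[
 x_k^{-1}\E_e[eG(x_ke)]=\E_eG'(x_ke)+O\Bigl(x_k\sup_{|y|\le x_k}|G''(y)|\Bigr).
\]
Apply this to $G=B^\nu\varrho$ and to $G=B^\nu u\varrho$, integrate the other elements under $P$, and sum over $\nu$. The density varies by a bounded factor on $|y|\le x_k$, so the total errors are $O(\xi n)$ and $O(\xi n^2)$. Now subtract the result for $k=j+1$ from the result for $k=j$. With $V=e_j\cdot B/x_j-e_{j+1}\cdot B/x_{j+1}$, we obtain
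\[
 Q[V]=-\delta_jQ[u]+O(\xi n),\qquad
 Q[uV]=-\delta_jQ[u^2]+Q[B\cdot\mathsf H_jB]+O(\xi n^2).
\]
Consequently,
\begin{align*}
 Q[B\cdot\mathsf H_jB]&=\delta_j\Var_Q(u)+\Cov_Q(u,V)+O(\xi n^2)\\
 &\le\delta_jn^2+n\Var_Q(V)^{1/2}+O(\xi n^2).
\end{align*}
Writing $\Sigma=\Cov(B\mid\cF_j)$, we also have
\[
 Q[B\cdot\mathsf H_jB\mid\cF_j]\ge\operatorname{tr}(\mathsf H_j\Sigma)\ge\zeta_{j+1}\nrm\Sigma_{\mathrm{HS}}^2.
\]
Finally, Lemma~\ref{lem:calc}(c) gives $\zeta_1\Var_Q(e_k\cdot B)\le\partial_{x_k}^2X_0$ and $|\partial_{x_k}X_0|\le n$. Integrating in $x_k$ yields $\E_x\Var_Q(e_k\cdot B)\le2n/(\zeta_1\xi)$. Hence $\E_x\Var_Q(V)\le C_\zeta n/\xi^3$, which finishes the proof.
\end{proof}

\subsection{Probes}

Let $\mathsf P_L=[q]$ and $\mathsf P_{k-1}=\Prob(\mathsf P_k)$. These are compact spaces in the weak topology. The successive conditional laws at vertex $i$ are
\[
 \mu_L^i=\sigma_i,\qquad\mu_{k-1}^i=\Law(\mu_k^i\mid\cF_{k-1})\in\mathsf P_{k-1}.
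\]
Let $\mathfrak F_L$ consist of the deterministic functions $[q]\to[-1,1]$. For $1\le k<L$, a field $\phi\in\mathfrak F_k$ selects one of finitely many fields $\phi_z\in\mathfrak F_{k+1}$, with probabilities $b_z$, using an element with time $\zeta_{k+1}$. Define $w_\phi\in C(\mathsf P_k)$ by $w_\phi=e^\phi$ for $k=L$, and otherwise by
\begin{equation}\label{eq:w}
 w_\phi(\mu)=\Bigl(\sum_zb_z\int w_{\phi_z}\,d\mu\Bigr)^{\zeta_k/\zeta_{k+1}}.
\end{equation}
These functions take values in $[e^{-1},e]$, and they depend only on the part of the grid from $\zeta_k$ upward. By induction, the recursion \eqref{eq:rec} under $Q$, started from a fresh copy of $\phi(\sigma_i)$, has $k$th term $\zeta_k^{-1}\log w_\phi(\mu_k^i)$.

\begin{lemma}\label{lem:dense}
The linear span of $\{w_\phi:\phi\in\mathfrak F_k\}$ is dense in $C(\mathsf P_k)$.
\end{lemma}

\begin{proof}
This is clear for $k=L$. Suppose it holds for $k+1$. For $\phi_1,\ldots,\phi_m\in\mathfrak F_{k+1}$, put $\ell_z(\mu)=\int(w_{\phi_z}-1)\,d\mu$. Selecting these fields with small probabilities $b_z$, and the zero field otherwise, produces the function $(1+\sum_zb_z\ell_z)^c$ with $c=\zeta_k/\zeta_{k+1}\in(0,1)$. Its mixed derivative in $b_1,\ldots,b_m$ at zero is a uniform limit of finite differences, and equals
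\[
 c(c-1)\cdots(c-m+1)\,\ell_1\cdots\ell_m.
\]
The coefficient is not zero. So the closed span contains the algebra generated by the constants and all functions $\ell_z$. This algebra separates points by the induction hypothesis, and the Stone--Weierstrass theorem applies.
\end{proof}

A \emph{probe type} $a$ has a level $k$ and a parameter $p=p_a\in(0,1]$. At a vertex $i$, it specifies a \emph{readout} $B$, an energy, and a \emph{target} $Y_a^i$. There are two kinds.
\begin{itemize}[itemsep=1pt]
\item A \emph{marked type} has $k<L$ and a field $\phi\in\mathfrak F_k$. Its readout is a Bernoulli$(p)$ element with time $\zeta_k$, its energy is $B\phi(\sigma_i)$, and $Y_a^i=Q[w_\phi(\mu_k^i)\mid\cF_{k-1}]$.
\item A \emph{spin type} has $k=L$ and a color $c$. Its energy is zero, and $B=Y_a^i=\one\{\sigma_i=c\}$. Here $p$ serves only as an error tolerance.
\end{itemize}
A \emph{probe family} is a finite list of types with positive probabilities $\kappa_a$. It is \emph{invariant} if this distribution of types is preserved when the color argument is composed with any $g\in\Gamma$. Fix $\xi>0$ with $2L\xi\le\min_ap_a$, and let $x\in[\xi,2\xi]^L$. A \emph{probe} is the field that draws its type at time $0$ and equals its energy plus $B\sum_lx_le_l$, where $e_l$ is its own uniform sign with time $\zeta_l$. It is bounded by $2$.

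Given $(\eps,f)$ and $\eps'\in(0,1-\eps)$, let $f_x$ be the field that chooses at time $0$ between $f$ and a probe, with probabilities proportional to $\eps$ and $\eps'$. The \emph{probed model} is $\cM_N(\eps+\eps',f_x)$. Its number of probes of type $a$ is Poisson with mean $\Lambda_a=\kappa_a\eps'h_N$. All probes share the same $x$. Unless we say that $x$ is fixed, $\E$ includes its uniform average.

For bounded variables $Y=(Y^i)_{i\le N}$ in the probed model, define the seminorms
\[
 \nrm Y=\bigl(\E Q\Av(Y^\iota)^2\bigr)^{1/2},\qquad
 [Y]_j=\E Q\max_{u\in[-1,1]^N}\Var\bigl(\Av u_\iota Y^\iota\mid\cF_j\bigr)^{1/2}.
\]
By Jensen's inequality,
\begin{equation}\label{eq:semi}
 [Y]_j\le\nrm Y,\qquad [Y]_j^4\le\E Q\Av\Cov(Y^\iota,Y^{\iota'}\mid\cF_j)^2.
\end{equation}
We write $\Var_x$ for the variance under the disorder and $Q$ together, with $x$ fixed. Let $S_a$ be the sum of the readouts of all probes of type $a$.

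\begin{lemma}\label{lem:read}
There is an absolute constant $C$ such that, for a type $a$ with level $k$ and parameter $p$, and for $1\le j<k$,
\begin{equation}\label{eq:read1}
 [Y_a]_j^4\le\frac1{p^4\kappa_a^2}\Bigl(\frac{\delta_j}{\zeta_{j+1}}+C_\zeta\xi\Bigr)+Cp+o(1).
\end{equation}
If the type is marked, then for fixed $x$,
\begin{equation}\label{eq:read2}
 \Var_x(\Av Y_a^\iota)\le(p\Lambda_a)^{-2}\Var_x(S_a)+Cp+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let the type be marked, and write $Y=Y_a$. Add two probes of this type at $\iota$ and $\iota'$, with readouts $B$ and $B'$. Let $U$ be their sum, $(U_l)$ its recursion under $Q$, and $Q^+$ the tilt of $Q$ by $U$. We always have $|U_k|\le4$. Moreover,
\[
 U_k=0\ \text{ if }B=B'=0,\qquad
 e^{\zeta_kU_k}=w_\phi(\mu_k^\iota)+O(p)\ \text{ if }B=1,\ B'=0,
\]
because the signs of a probe contribute at most $2L\xi\le p$. All implied constants here are absolute. Under $Q$, the readouts $B,B'$ are independent of each other, of $\cF_{k-1}$, and of the original system. Hence $e^{\zeta_kU_{k-1}}=1+O(p\zeta_k)$, so $U_l=O(p)$ for every $l<k$. By summation by parts as in \eqref{eq:density}, the density of $Q^+$ with respect to $Q$ on $\cF_{k-1}$ is $e^{O(p)}$. Also,
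\[
 Q^+[B\mid\cF_{k-1}]=Q\bigl[Be^{\zeta_k(U_k-U_{k-1})}\mid\cF_{k-1}\bigr]=p\bigl(Y^\iota+O(p)\bigr).
\]
The same holds for $B'$, and also when only one probe is added.

Now index the probes of type $a$ in the probed model by $\nu$, and put $m^\nu=Q[B^\nu\mid\cF_{k-1}]$. Their number is Poisson. So an expected sum over ordered pairs of distinct probes equals $\Lambda_a^2$ times the expectation for two added probes, and similarly for one probe. By Lemma~\ref{lem:calc}(b), the measure of the enlarged model is $Q^+$. The diagonal terms contribute $O(N)$ before normalization, and we obtain
\begin{align}
 (p\Lambda_a)^{-\ell}\,\E Q\Bigl(\sum_\nu m^\nu\Bigr)^\ell&=\E Q(\Av Y^\iota)^\ell+O(p)+o(1),\qquad\ell=1,2,\label{eq:mecke1}\\
 (p^2\Lambda_a)^{-2}\,\E Q\sum_{\nu,\nu'}\Cov(m^\nu,m^{\nu'}\mid\cF_j)^2&=\E Q\Av\Cov(Y^\iota,Y^{\iota'}\mid\cF_j)^2+O(p)+o(1).\label{eq:mecke2}
\end{align}
Both hold for fixed $x$, uniformly in $x$. Since $\sum_\nu m^\nu=Q[S_a\mid\cF_{k-1}]$ has variance at most $\Var_x(S_a)$, equation \eqref{eq:mecke1} gives \eqref{eq:read2}.

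Since $j\le k-1$, we have $0\preceq\Cov((m^\nu)\mid\cF_j)\preceq\Cov((B^\nu)\mid\cF_j)$. The double sum in \eqref{eq:mecke2} is therefore at most the squared Hilbert--Schmidt norm of the conditional covariance matrix of all readouts, of all types. We bound this by Lemma~\ref{lem:signs}, given the disorder. The total number of probes has law $\Poi(\eps'h_N)$, so \eqref{eq:semi} gives \eqref{eq:read1}.

For a spin type, two added probes have $|U|\le2p$, so the density of $Q^+$ is $e^{O(p)}$ on all of $\cF_L$. Then \eqref{eq:mecke2} holds with $B^\nu$ in place of $m^\nu$ and $\Lambda_a$ in place of $p^2\Lambda_a$, and we conclude in the same way.
\end{proof}

\subsection{The choice of the grid}

We will retain only $r\ge2$ levels $k_1<\cdots<k_r=L$, whose times satisfy
\begin{equation}\label{eq:times}
 t_s:=\zeta_{k_s}\in\bigl[(s-\tfrac12)/r,\ s/r\bigr].
\end{equation}
Let $\mathsf K_r=[q]$ with the discrete metric, and let $\mathsf K_s=\Prob(\mathsf K_{s+1})$ with the metric $W_1$. The conditional laws along the retained levels are
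\[
 \lambda_r^i=\sigma_i,\qquad\lambda_s^i=\Law(\lambda_{s+1}^i\mid\cF_{k_s})\in\mathsf K_s.
\]
Each $\lambda_s^i$ is a continuous function of $\mu_{k_s}^i$, and this function does not depend on $Q$. Indeed, $\Law(\mu_{k_{s+1}}^i\mid\cF_{k_s})$ is obtained from $\mu_{k_s}^i$ by repeatedly taking barycenters. By induction, $\lambda_s^i$ is its image under a continuous map.

\begin{proposition}\label{prop:grid}
Fix $(\eps,f)$, $\eps'$, $r$, $\eta>0$, and finite sets $\cW_s\subset C(\mathsf K_s)$ for $s\le r$. There are a grid, an invariant probe family, and $\xi>0$ with the following property. For all large $N$, there are nonrandom levels satisfying \eqref{eq:times} such that:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item for $s\le r$ and $W\in\cW_s$, there are coefficients $c_a$, indexed by types of level $k_s$, with
\[
 \Bigl\|W(\lambda_s)-\sum_ac_aY_a\Bigr\|\le2\eta,\qquad\sum_a|c_a|\,p_a^{1/4}\le\eta;
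\]
\item for $s<r$ and $W\in\cW_{s+1}$, we have $[W(\lambda_{s+1})]_{k_s}\le C\eta$, with an absolute constant $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the number of candidates.} Let $s<r$, suppose that $k_{s+1},\ldots,k_r$ are given, and put $\lambda^i_{(k)}=\Law(\lambda_{s+1}^i\mid\cF_k)$. By the Stone--Weierstrass theorem, each $W\in\cW_s$ is within $\eta/4$ of a polynomial $\widetilde W$ in finitely many integrals $\int v\,d\lambda$, with $v\in C(\mathsf K_{s+1})$. Each $\int v\,d\lambda^i_{(k)}$ is a bounded martingale in $k$. Therefore
\[
 \sum_k\sum_{W\in\cW_s}\bigl\|\widetilde W(\lambda_{(k)})-\widetilde W(\lambda_{(k-1)})\bigr\|^2\le C(\cW_s,\eta).
\]
Fix a positive integer $n_s\ge4C(\cW_s,\eta)/\eta^2$. Among any $n_s$ candidate levels below $k_{s+1}$, there is one at which all these increments have norm at most $\eta/2$. Take it as $k_s$. Since $W(\lambda_{(k_s-1)})$ is $\cF_{k_s-1}$-measurable, we get
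\begin{equation}\label{eq:shift}
 \bigl\|W(\lambda_s)-Q[W(\lambda_s)\mid\cF_{k_s-1}]\bigr\|\le\eta\qquad(W\in\cW_s).
\end{equation}
The number $n_s$ does not depend on the grid, the probes, or $N$.

\emph{Step 2: the grid and the probes.} We construct them in stages $s=r,\ldots,1$. The types of each stage share total probability $1/r$ equally, and they have a common parameter $p_s$. The grid initially consists of $1$ and the positive times of $f$. Stage $r$ consists of the $q$ spin types, with $p_r$ so small that $\sum_c|W(c)|p_r^{1/4}\le\eta$ for $W\in\cW_r$.

At stage $s<r$, choose $\Delta_s>0$ so that
\begin{equation}\label{eq:gap}
 2r\Delta_s\le p_a^5\kappa_a^2\quad\text{for every type $a$ of stage }s+1.
\end{equation}
Add to the grid $n_s+1$ times in $((s-\frac12)/r,s/r)$, all within distance $\Delta_s$ of each other. The first $n_s$ of them are the candidates for $k_s$. The grid is now final from these times upward, so the classes $\mathfrak F_k$ at the candidates are determined.

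For each choice of candidates $k_s,\ldots,k_{r-1}$ and each $W\in\cW_s$, view $W(\lambda_s)$ as a continuous function of $\mu_{k_s}$. By Lemma~\ref{lem:dense}, it is uniformly within $\eta$ of a finite sum $\sum_ac_aw_{\phi_a}$ with $\phi_a\in\mathfrak F_{k_s}$. Choose $p_s$ so that $\sum_a|c_a|p_s^{1/4}\le\eta$ for each of these finitely many sums. The types of stage $s$ are the marked types with fields $\phi_a(g\,\cdot)$ at the corresponding levels, listed for all these $\phi_a$ and all $g\in\Gamma$. (If the list is empty, use the zero field.) The resulting family is invariant.

When the grid is complete, choose $\xi$ so that $2L\xi\le p_a$ and $C_\zeta\xi\le p_a^5\kappa_a^2$ for every type.

\emph{Step 3: the estimates.} Given $N$, select $k_{r-1},\ldots,k_1$ in this order by Step~1. For $s=r$, part (a) holds with no error. For $s<r$, take the conditional expectation of the uniform approximation given $\cF_{k_s-1}$, and use \eqref{eq:shift}. For (b), let $j=k_s$. Then $\delta_j/\zeta_{j+1}\le2r\Delta_s$, so \eqref{eq:read1} and \eqref{eq:gap} give $[Y_a]_j\le Cp_a^{1/4}$ for all types of stage $s+1$ and all large $N$. Part (b) now follows from (a), \eqref{eq:semi}, and the triangle inequality.
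\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{From the cavity functional to a trial}

A measure $\omega\in\Prob(\mathsf K_1)$ defines a trial $\tau_\omega$. We sample $\lambda_1$ from $\omega$ at time $0$, sample $\lambda_{s+1}$ from $\lambda_s$ using a uniform element with time $t_{s+1}$, and set $\tau_\omega=\lambda_r$. The probed model supplies the random measure
\[
 \omega_N=\Av\delta_{\lambda_1^\iota}.
\]
Until Section~\ref{sec:end}, $C$ depends only on $D_*$, $K$, $\psi_*$, and $\sup|f|$. The constant $C_r$ may also depend on $r$.

\begin{lemma}\label{lem:factor}
Given $r$ and $\gamma>0$, there are finite sets $\cW_2,\ldots,\cW_r$ and $\eta_0>0$ such that, for every $\cW_1$ and $\eta\le\eta_0$, the probed model of Proposition~\ref{prop:grid} satisfies
\begin{equation}\label{eq:factor}
 \liminf_NF_N(\eps,f)\ge\liminf_N\E Q\,\cP_{\eps,f}(\tau_{\omega_N})-C(r^{-1/2}+\eps')-\gamma.
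\end{equation}
Moreover, $\omega\mapsto\cP(\tau_\omega)$ is $C_r$-Lipschitz for the metric $W_1$.
\end{lemma}

\begin{proof}
The probed model and $\cM_N(\eps,f)$ can be coupled so that they differ in $O(\eps'N)$ bounded factors on average. We sum Lemma~\ref{lem:ass} over $N$ and average over $x$. This shows that the left side of \eqref{eq:factor} is at least $\liminf\cC_N-C\eps'$, where $\cC_N$ is now the cavity functional of the probed model, averaged over $x$. At a further cost $C\eps'$, we may use in $\cC_N$ the function $A$ and the constant $c_\eps$ of the model $(\eps,f)$.

Freeze the disorder of the new factors. Each of the two terms of $\cC_N$ then involves a variable
\[
 U=G(\sigma_{\iota_1},\ldots,\sigma_{\iota_m},z),\qquad m\le C,\quad|G|\le C,
\]
where $z$ collects $\sigma_0$ and the elements of the new fields. Round the parameters of the recursion: use $0$ at the levels up to $k_1$, and $t_{s+1}$ at the levels in $(k_s,k_{s+1}]$. By \eqref{eq:times} and Lemma~\ref{lem:calc}(d), this changes $\Phi_Q(U)$ by at most $Cr^{-1/2}$. Levels with equal parameters merge. Splitting $z=(z_1,\ldots,z_r)$ accordingly, the rounded value is $\E_{z_1}Q[U_1]$, where
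\[
 U_r=U,\qquad U_s=t_{s+1}^{-1}\log\E_{z_{s+1}}Q\bigl[e^{t_{s+1}U_{s+1}}\mid\cF_{k_s}\bigr].
\]
Here $Q$ acts only on the elements of the probed model. Define functions of $m$ points of $\mathsf K_s$ and of $z_1,\ldots,z_s$ by
\[
 G_r=G,\qquad G_s(\lambda^1,\ldots,\lambda^m)=t_{s+1}^{-1}\log\E_{z_{s+1}}\int e^{t_{s+1}G_{s+1}}\,d\lambda^1\cdots d\lambda^m.
\]
By induction, $|G_s|\le C$ and $G_s$ is $C_r$-Lipschitz in each $\lambda$, uniformly in $z$. The same rounding turns the corresponding term of $\cP_{\eps,f}(\tau_\omega)$ into $\E_{z_1}\int G_1\,d\omega^{\otimes m}$, again at a cost $Cr^{-1/2}$. When $\eps=0$, this last rounding changes nothing, which proves the Lipschitz claim.

Since $\Av G_1(\lambda_1^{\iota_1},\ldots,\lambda_1^{\iota_m})=\int G_1\,d\omega_N^{\otimes m}$, it remains to make $\mathrm{err}_1$ small, where
\[
 \mathrm{err}_s=\E\,\E_zQ\Av\bigl|U_s-G_s(\lambda_s^{\iota_1},\ldots,\lambda_s^{\iota_m})\bigr|.
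\]
We have $\mathrm{err}_r=0$. With $T=e^{t_{s+1}G_{s+1}}$, the two recursions and the bound $t_{s+1}\ge1/r$ give
\begin{equation}\label{eq:err}
 \mathrm{err}_s\le C_r\,\mathrm{err}_{s+1}+C_r\,\E\,\E_zQ\Av\Bigl|Q\bigl[T(\lambda_{s+1}^{\iota_1},\ldots,\lambda_{s+1}^{\iota_m})\mid\cF_{k_s}\bigr]-\int T\,d\lambda_s^{\iota_1}\cdots d\lambda_s^{\iota_m}\Bigr|.
\end{equation}
Let $\cW_{s+1}$ be a finite continuous partition of unity on $\mathsf K_{s+1}$ whose supports have diameter at most $\gamma'$. For fixed $z$, the function $T$ is uniformly within $C_r\gamma'$ of a linear combination of the products $W^{(1)}\otimes\cdots\otimes W^{(m)}$ of members of $\cW_{s+1}$, with coefficients bounded by $C$.

Suppose that $|S|\le1$ and that $S$ does not depend on $\iota$. Choosing $u_i$ to be the sign of $\Cov(Y^i,S\mid\cF_j)$ and applying the Cauchy--Schwarz inequality, we get
\[
 \Av\bigl|\Cov(Y^\iota,S\mid\cF_j)\bigr|\le\max_{u\in[-1,1]^N}\Var\bigl(\Av u_\iota Y^\iota\mid\cF_j\bigr)^{1/2}.
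\]
We use this to split off the factors of each product one at a time, with $S$ the product of the remaining factors. By Proposition~\ref{prop:grid}(b), the last term in \eqref{eq:err} is at most $C_r(\gamma'+|\cW_{s+1}|^{C}\eta)$. Choosing first $\gamma'$ and then $\eta_0$ makes $\mathrm{err}_1$ as small as required.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

Every realization of $\omega_N$ gives a trial, so the expectation in \eqref{eq:factor} is at least $\inf_\tau\cP_{\eps,f}(\tau)$. Letting $\gamma,\eps'\to0$ and $r\to\infty$ proves the lower bound in Theorem~\ref{thm:fields}. Together with Appendix~\ref{sec:upper}, this proves that theorem for every field.

\subsection{Symmetry}\label{sec:symmetry}

We now assume \eqref{eq:convex} and take $\eps=0$. For fixed $x$, the probed model is $\cM_N(\eps',f_x)$, and Theorem~\ref{thm:fields} applies to it.

\begin{lemma}\label{lem:conc}
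For every marked type $a$ and every fixed $x$, we have $\Var_x(S_a)=o(N^2)$.
\end{lemma}

\begin{proof}
Let $f_{x,t}$ be obtained from $f_x$ by adding $tB$ when the type is $a$. This is a field, and its Hamiltonian is $H_N+tS_a$. By Theorem~\ref{thm:fields},
\[
 \varphi(t):=\lim_NN^{-1}\E\Phi(H_N+tS_a)=\inf_\tau\cP_{\eps',f_{x,t}}(\tau).
\]
The first expression is convex in $t$ by Lemma~\ref{lem:calc}(c). In the functional, $t$ appears only in the vertex term, where it multiplies a variable with values in $[0,D_*]$. By the same lemma, the second derivative of the functional is at most $D_*^2$ for every trial. Using an almost optimal trial at $t=0$, we get
\[
 \varphi(t)+\varphi(-t)-2\varphi(0)\le D_*^2t^2.
\]
Hence the convex function $\varphi$ is differentiable at zero.

By Lemmas~\ref{lem:calc}(b) and~\ref{lem:stable}, $N^{-1}\Phi_Q(tS_a)\to\varphi(t)-\varphi(0)$ in probability. Monotonicity in the parameters gives $Q[e^{\zeta_1tS_a}]\le e^{\zeta_1\Phi_Q(tS_a)}$. For $t,c>0$, Markov's inequality yields
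\[
 Q\bigl(S_a/N\ge\varphi'(0)+c\bigr)\le\exp\Bigl(\zeta_1\bigl(\Phi_Q(tS_a)-Nt(\varphi'(0)+c)\bigr)\Bigr).
\]
For small $t$, the right side tends to zero in probability. Negative $t$ gives the other tail. Since $0\le S_a/N\le D_*$, the variance of $S_a/N$ tends to zero.
\end{proof}

Fix $r,\eps',\gamma$, and take $\cW_2,\ldots,\cW_r$ from Lemma~\ref{lem:factor}. Let $\cW_1$ be a finite $\gamma$-net, in the supremum norm, of the $1$-Lipschitz functions $\mathsf K_1\to[0,1]$. For $W\in\cW_1$, we have $\int W\,d\omega_N=\Av W(\lambda_1^\iota)$. Proposition~\ref{prop:grid}(a), inequality \eqref{eq:read2}, Lemma~\ref{lem:conc}, and bounded convergence in $x$ give
\[
 \E_x\Var_x\Bigl(\int W\,d\omega_N\Bigr)^{1/2}\le2\eta+\sum_a|c_a|\bigl(Cp_a+o(1)\bigr)^{1/2}\le C\eta
\]
for large $N$. Let $\bar\omega_{N,x}$ be the mean of $\omega_N$ under the disorder and $Q$, with $x$ fixed. By Kantorovich duality,
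\begin{equation}\label{eq:close}
 \E Q\,W_1(\omega_N,\bar\omega_{N,x})\le2\gamma+C|\cW_1|\eta.
\end{equation}

The group $\Gamma$ acts on each $\mathsf K_s$ by push-forward, and $\bar\omega_{N,x}$ is invariant under this action. To see this, compose every clause and every probe with a fixed $g\in\Gamma$. The law of the model is unchanged, because $\Gamma$ is a symmetry group and the probe family is invariant. Since $g$ preserves $\pi$, the measure $Q$ is replaced by its image under $\sigma\mapsto g^{-1}\sigma$. The levels $k_s$ are nonrandom, so $\omega_N$ is replaced by $g^{-1}\omega_N$.

Next, let $\omega$ be invariant, and let $g$ be a uniform element of $\Gamma$ with time $0$. The symmetric trial $g\tau_\omega$ is generated by the chain $(g\lambda_s)$. This chain has the same transitions as $(\lambda_s)$ and the same initial law $\omega$. Therefore $\cP(\tau_\omega)=\cP(g\tau_\omega)$.

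We combine this with \eqref{eq:factor}, \eqref{eq:close}, and the Lipschitz bound in Lemma~\ref{lem:factor}:
\[
 \lim_NF_N(0,0)\ge\inf_{\tau\ \mathrm{symmetric}}\cP(\tau)-C(r^{-1/2}+\eps')-\gamma-C_r\bigl(2\gamma+C|\cW_1|\eta\bigr).
\]
Let $\eta\to0$, then $\gamma\to0$, and finally $r\to\infty$ and $\eps'\to0$. The left side is $\inf_\tau\cP(\tau)$ by Theorem~\ref{thm:fields}, so the two infima are equal. By Lemma~\ref{lem:calc}(d), moving the time-$0$ elements of a trial to a small positive time changes $\cP$ arbitrarily little. Thus trials with only positive times suffice in both infima.

\subsection{Completion of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ have finite mean, and put $c_*=\E(D-D_*)_+$ for a positive integer $D_*$. In a model without fields, $\Phi(H_N)$ is the logarithm of the partition function. Compare \eqref{eq:Z} with the model $\cM_N(0,0)$ for the degree $D\wedge D_*$. After sorting both degree sequences, their expected $\ell^1$ distance is at most $Nc_*+o(N)$. The expected absolute difference of the clause counts satisfies the same bound. By Lemma~\ref{lem:stable},
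\[
 \limsup_N\E\bigl|N^{-1}\log Z_N-F_N(0,0)\bigr|\le Cc_*,
\]
where $C$ does not depend on $D_*$. Truncating $D$ changes \eqref{eq:P} by at most $Cc_*$, uniformly over trials. All claims now follow from Theorem~\ref{thm:fields} and Section~\ref{sec:symmetry} as $D_*\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
For a twisted clause, the polynomial in \eqref{eq:convex} is $\Psi_n(\bar R,\ldots,\bar R)$, where $\bar R$ is the average of $R$ under the diagonal action of $\Gamma$. It is convex because $\bar R$ is linear in $R$. Mixtures preserve convexity, and $\Gamma$ remains a symmetry group. So Theorem~\ref{thm:main} applies for every $\vartheta$, and it suffices to show that twisting does not change $\cP(\tau)$ when $\tau=g\tau'$ is symmetric.

Condition on all the twists. In the vertex term, write
\[
 \theta(g_1\tau_1,\ldots,g_{K-1}\tau_{K-1},g_K\sigma_0)=\theta'(g_K^{-1}g_1\tau_1,\ldots,g_K^{-1}g_{K-1}\tau_{K-1},\sigma_0),
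\]
where $\theta'=\theta(g_K\,\cdot,\ldots,g_K\,\cdot)$ has the law of $\theta$. Each remaining permutation is absorbed by the uniform element $g$ in its own copy of $\tau$. The edge term is handled in the same way.

For the Potts model, $-\log q\le N^{-1}\log Z_N+\beta\mathcal E_N/N\le0$. Divide by $\beta$, and let first $N$ and then $\beta$ tend to infinity. This proves the claim about $\mathcal E_N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
For $q=K=2$, a Potts clause is a bond with $J=-1$, and a twisted clause is a bond with a uniform sign. We take $\vartheta=2(1-\rho)$. The maximum in the statement is $M_N-2\mathcal E_N$, and $\operatorname{MaxCut}=M_N-\mathcal E_N$ when $\rho=1$. Since $M_N/N\to d/2$, both limits follow from Corollary~\ref{cor:twist}.

To impose the constraint, fix $\beta>0$ and add $t\sum_i\sigma_i$ to the exponent in \eqref{eq:Z}. Up to normalization this only changes $\pi$, so Theorem~\ref{thm:main} applies with the trivial group. The limit $\varphi(t)$ is the infimum of \eqref{eq:P} with $t\sigma_0$ added in the vertex term. It is even by spin-flip symmetry, and $\varphi(t)+\varphi(-t)-2\varphi(0)\le t^2$ as in Lemma~\ref{lem:conc}. Thus $\varphi(t)\le\varphi(0)+t^2/2$.

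By Markov's inequality, for each $c>0$ the configurations with $|\sum_i\sigma_i|\le cN$ carry at least half of $Z_N$, with probability tending to one. One of them then violates at most $\mathcal E_N+(N+1)\beta^{-1}\log2$ bonds. Flipping at most $cN$ spins balances it, at a cost bounded by the sum of the $\lceil cN\rceil$ largest degrees. By convergence in $W_1$, the mean of this sum divided by $N$ vanishes as $N\to\infty$ and then $c\to0$. Letting $\beta\to\infty$ proves convergence in probability. Convergence in $L^1$ follows because $M_N/N$ is uniformly integrable.
\end{proof}

\appendix
\section{The interpolation upper bound}\label{sec:upper}

We prove that \eqref{eq:convex} implies $\limsup F_N(\eps,f)\le\cP_{\eps,f}(\tau)$ for every trial. This is the interpolation of \cite{FL,PT,CDGS}, carried out on the free half-edges; compare \cite{FLT,LO}. We give the details because we need it in the presence of hierarchical fields.

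Put $h=(1-\eps)h_N$. For $u\in[0,1]$, attach three independent families of factors by a uniform injection:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\Poi(uh/K)$ clauses;
\item $\Poi((1-u)h)$ copies of the field $\theta(\tau_1,\ldots,\tau_{K-1},\cdot)$;
\item $\Poi(\eps h_N)$ copies of $f$.
\end{enumerate}
The mean number of slots is $h_N$, so the estimate on the number of free half-edges holds uniformly in $u$. Let $\varphi_N(u)$ be the mean of $\Phi$ for this Hamiltonian. Then $\varphi_N(1)=NF_N(\eps,f)$. At $u=0$, $\Phi$ is a sum over the vertices by additivity. The numbers of factors (ii) and (iii) at a given vertex converge in law to $(D',D'')$. Hence
\[
 \varphi_N(0)=N\,\E\Phi\bigl(A((\tau_{\nu,j}))\bigr)+o(N).
\]

Let $I_1$ and $I_2$ be the mean increments of $\Phi$ when one factor of kind (i) or (ii) is added. Poisson differentiation gives $\varphi_N'(u)=(h/K)(I_1-KI_2)$. By additivity, $I_3=\E\Phi(\theta(\tau_1,\ldots,\tau_K))$ is the mean increment when this independent term is added to the Hamiltonian.

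By \eqref{eq:rpc}, each of the three increments has the form $\E\log\langle1-\psi\rangle$. Here $\langle\cdot\rangle$ is the Gibbs average over the leaf $\alpha$ and the elements with time $1$. Take $n$ replicas $(\alpha_\ell,\sigma^\ell)$. Let $R$ be the law of $(\sigma_\iota^1,\ldots,\sigma_\iota^n)$ under the choice of $\iota$. Let $R'$ be the law of $(\tau_{\alpha_1},\ldots,\tau_{\alpha_n})$ for a fresh copy of the trial, with the leaves fixed and with separate time-$1$ elements in each replica.

Expand $\log(1-y)=-\sum_ny^n/n$, which converges uniformly for $|y|\le\psi_*$. Integrating the new clause and its independent arguments gives
\begin{align*}
 I_1-KI_2+(K-1)I_3=-\sum_{n\ge1}\frac1n\E\bigl\langle&\Psi_n(R,\ldots,R)-K\Psi_n(R',\ldots,R',R)\\
 &+(K-1)\Psi_n(R',\ldots,R')\bigr\rangle+o(1).
\end{align*}
The form $\Psi_n$ is symmetric and multilinear. So the expression in brackets is the value at $R$ of the polynomial in \eqref{eq:convex} minus its tangent at $R'$, and it is nonnegative. Therefore $\varphi_N'(u)\le-Nc_\eps I_3+o(N)$ uniformly in $u$. Integrating over $[0,1]$ gives $F_N(\eps,f)\le\cP_{\eps,f}(\tau)+o(1)$.

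\end{document}
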